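# The Riemannian Birkhoff conjecture is false: deforming metrics without changing their dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glutsyuk, Izmestiev and Tabachnikov conjectured that a strictly convex Riemannian billiard whose boundary has a neighbourhood foliated by caustics must be a Liouville billiard. We disprove this with real-analytic metrics on the disc, arbitrarily close to the Euclidean one. They are nowhere Liouville, yet closed convex caustics foliate the whole punctured disc. The same method gives real-analytic metrics on $S^2$ whose lowest polynomial integral has any prescribed degree $n\ge3$, superintegrable when $n$ is odd. It also shows that no real-analytic metric on $S^2$ is determined by its geodesic flow.

## 1. Results

### 1.1 Billiards

A *caustic* is a curve such that a billiard trajectory tangent to it remains tangent after every reflection. Birkhoff's conjecture says that a strictly convex planar table is an ellipse if closed caustics foliate a neighbourhood of its boundary.

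Bialy [B] proved that a planar table whose whole phase annulus is foliated by non-contractible invariant curves is a disc. Local and centrally symmetric versions of the conjecture were proved in [ADK, KS, BM2]. A proof for smooth planar tables of positive curvature was posted in 2026 [OAI].

On a Riemannian surface, the analogues of ellipses are the coordinate lines of *Liouville metrics* $(U(x)-V(y))(dx^2+dy^2)$. Glutsyuk, Izmestiev and Tabachnikov proposed the following generalization, which implies Birkhoff's conjecture.

> **Conjecture** [GIT, Conjecture 1]. Consider a Riemannian annulus with a strictly convex boundary component $\Gamma$. If a neighbourhood of $\Gamma$ is foliated by caustics, then the metric near $\Gamma$ is Liouville and $\Gamma$ is a coordinate line.

They proved this under the extra assumption that each leaf is a caustic of every leaf outside it. For non-closed arcs, smooth foliations by caustics exist without any such restriction [Gl]. To my knowledge the conjecture itself has remained open.

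**Theorem A.** On the closed unit disc $D=\{z=re^{i\varphi}:r\le1\}$ there are metrics $g_t=\Lambda_t|dz|^2$, real-analytic in $(t,z)$, with
$$\Lambda_t=1+8t\,(63r^8-84r^6+25r^4)\cos4\varphi+O(t^2),$$
such that the following hold for all small $t$.

1. The boundary is strictly convex. The billiard map is conjugate to that of the Euclidean disc by an analytic area-preserving diffeomorphism of the closed phase annuli.
2. $D\setminus\{0\}$ is analytically foliated by closed strictly convex curves. One of them is $\partial D$, and all the others are caustics.
3. If $t\neq0$, then $g_t$ is not Liouville on any nonempty open set.

So the conjecture fails even for analytic, globally integrable perturbations of the round billiard.

### 1.2 Polynomial integrals on the sphere

Let $d(g)$ be the least degree of a first integral of the geodesic flow that is polynomial in the momenta and is not a function of the energy.

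Analytic metrics on $S^2$ with $d(g)=3,4$ are known [BKF, DM]. Kiyohara [Ki] constructed smooth metrics with integrals of every degree, and Matveev [M] proved that they have no integral of lower degree. These metrics are round on an open set, so they are not analytic. I know of no earlier analytic example with $5\le d(g)<\infty$.

A metric is *superintegrable* if it has three functionally independent polynomial integrals, counting the energy. The known examples on $S^2$ are rotationally symmetric, so they have $d(g)=1$; see [MS, V, DMPS]. Problem 3.10 of [BMMT] asks for a superintegrable system on $S^2$ with no nontrivial integral of degree one or two.

**Theorem B.** For every $n\ge3$ there is an analytic family $g_t$ of real-analytic Zoll metrics on $S^2$, with $g_0$ round, such that $d(g_t)=n$ for all small $t\ne0$. If $n$ is odd, these metrics are superintegrable, with integrals of degrees $n$ and $2n-1$.

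This solves the geodesic-flow version of that problem. As worded in [BMMT], the problem also asks for a nonconstant potential, which we do not construct.

### 1.3 Flexibility of geodesic flows

Non-isometric metrics on $S^2$ with conjugate geodesic flows were known in special classes. These include Zoll metrics [Gu], the examples of [CK], and spheres of revolution [AM]. In fact the phenomenon is universal.

**Theorem C.** Every real-analytic metric $g$ on $S^2$ lies in an analytic family $g_t$, with $g_0=g$, whose geodesic flows are analytically conjugate with time preserved, and such that $g_t$ is not isometric to $g$ for small $t\ne0$. In particular, all the $g_t$ have the same length spectrum.

### 1.4 The idea

Bialy and Mironov [BM1] studied the equations for a polynomial integral on the torus. They observed that once the leading coefficient is fixed, the next equations form a pair of conservation laws that can be integrated for any metric. For cubic integrals this leaves one scalar equation. In complex notation, their conservation laws are $\bar\partial v=-3c\,\partial\Lambda$ with $c$ constant, and the remaining equation is $\operatorname{Re}\partial(\Lambda v)=0$.

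We make a reduction in every odd degree, which resembles theirs in the cubic case, but we do not solve the last equation. Its residual is a function on the surface that is a derivative along the geodesic flow. We use this residual as the velocity of the metric, and the dynamics then changes only by a conjugacy.

Locally, the resulting evolutions belong to the dispersionless Veselov–Novikov hierarchy (see [KoM]). A Cauchy–Kovalevskaya flow was used in [ABM] to produce integrable magnetic systems. Section 4 also draws on the fibrewise Hilbert transform identity of Pestov and Uhlmann [PU], and was suggested by LeBrun and Mason's description of Zoll surfaces [LM].

## 2. The mechanism

### 2.1 Notation

We use the bracket $\{A,C\}=A_p\cdot C_x-A_x\cdot C_p$ and write $X_A=\{A,\cdot\}$. Fix a background metric $g_*$, Euclidean or round. For $g=\Lambda g_*$, put $h=|p|_g$ and $X=X_h$. Thus $X$ generates the unit speed geodesic flow.

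An *angular function* is a function on $T^*M\setminus0$ that is positively homogeneous of degree zero. In an isothermal coordinate $z$, it is a function of $z$ and the angle $\theta$ of $p$. Its Fourier term $a(z)e^{ik\theta}$ is its *mode $k$*. Let $\Pi_0,\Pi_+,\Pi_-$ be the projections onto the zero, positive and negative modes.

A homogeneous polynomial of degree $n$ in $p$ is the same as $h^nA$, where $A$ has modes in $\{-n,-n+2,\dots,n\}$.

For $g=e^{2\lambda}|dz|^2$ we have the standard formula [GK]
$$X(ae^{ik\theta})=e^{-\lambda}(a_z-k\lambda_za)e^{i(k+1)\theta}+e^{-\lambda}(a_{\bar z}+k\lambda_{\bar z}a)e^{i(k-1)\theta}.\tag{1}$$
We write $\eta_+$ and $\eta_-$ for the raising and lowering parts of (1) for the *background* metric.

Derivatives in $x$ preserve modes, and derivatives in $p$ shift them by $\pm1$. Hence:
$$\text{if } a,c \text{ have modes } k,l,\text{ then }\{ha,c\}\text{ has only the modes }k+l\pm1.\tag{2}$$

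### 2.2 Two lemmas

**Lemma 1.** Let $g_t=\Lambda_tg_*$, and let $b_t$ be real angular functions with
$$\partial_t\Lambda=-2\Lambda\,Xb.\tag{3}$$
Put $B=hb$. Then $\partial_th=\{h,B\}$, and the Hamiltonian flow $\Phi_t$ of $B$ satisfies $h_t\circ\Phi_t=h_0$ wherever it is defined. So $\Phi_t$ conjugates the geodesic flows.

*Proof.* Since $h=\Lambda^{-1/2}|p|_{g_*}$, equation (3) gives $\partial_th=hXb=\{h,B\}$. Therefore $\frac d{dt}(h_t\circ\Phi_t)=(\partial_th+\{B,h\})\circ\Phi_t=0$. Finally, $\Phi_t$ is symplectic. ∎

Equation (3) requires $Xb$ to have only mode zero. For $m=3$, the next lemma resembles the Bialy–Mironov reduction.

**Lemma 2.** Let $m$ be odd. For $k=1,3,\dots,m$, let $v_k$ have mode $-k$, and suppose
$$\eta_-v_m=0,\qquad \eta_-v_{k-2}=-(\Lambda\,\eta_+v_k+k\,v_k\,\eta_+\Lambda)\quad(k\ge3).\tag{4}$$
Then $b=\operatorname{Re}\sum_k\Lambda^{k/2}v_k$ satisfies $Xb=\Lambda^{-1}\operatorname{Re}\eta_+(\Lambda v_1)$. So (3) becomes
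$$\partial_t\Lambda=-2\operatorname{Re}\eta_+(\Lambda v_1).\tag{5}$$

*Proof.* By (1),
$$X(\Lambda^{k/2}v_k)=\Lambda^{(k-3)/2}(\Lambda\eta_+v_k+kv_k\eta_+\Lambda)+\Lambda^{(k-1)/2}\eta_-v_k.$$
By (4), the sum over $k$ telescopes. ∎

### 2.3 Solving the evolution equations

We use the holomorphic form of the abstract Cauchy–Kovalevskaya theorem [Nir, Nis].

**Theorem (Nirenberg–Nishida).** Let $(E_s,\|\cdot\|_s)$, $s_1\le s\le s_2$, be complex Banach spaces with $E_s\subset E_{s'}$ and $\|\cdot\|_{s'}\le\|\cdot\|_s$ for $s'<s$. Let $U_0\in E_{s_2}$. Suppose there are constants $R,C$ such that, for all $s'<s$, the map $\mathcal V$ sends $\{\|U-U_0\|_s<R\}$ holomorphically into $E_{s'}$ with $\|\mathcal V(U)\|_{s'}\le C/(s-s')$. Then for each $s<s_2$, the problem $\partial_tU=\mathcal V(U)$, $U(0)=U_0$ has an $E_s$-valued solution holomorphic near $t=0$.

The Lipschitz hypothesis in [Nis] follows on a smaller ball from Cauchy's inequality. The Taylor coefficients of the solution are determined recursively, so the solution inherits any reality or parity condition on $U_0$ that $\mathcal V$ preserves.

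On both the disc and the sphere we will have two families of submultiplicative norms, $|\cdot|_s\le\|\cdot\|_s$, satisfying
$$|Yf|_s\le C\|f\|_s,\qquad \|f\|_{s'}\le \frac{C}{s-s'}|f|_s,\tag{6}$$
where $Y$ runs over a fixed frame of vector fields. The theorem then applies whenever $\mathcal V$ is holomorphic and bounded from a $\|\cdot\|_s$-ball to $|\cdot|_s$, uniformly in $s$.

## 3. Proof of Theorem A

Here $g_*=|dz|^2$, $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$. We write the functions of Lemma 2 as $v_k(z)e^{-ik\theta}$. Then $\eta_+,\eta_-$ act on the coefficients as $\partial,\bar\partial$.

### 3.1 Construction of the metrics

The Zernike polynomials are
$$Z_{jk}=\frac1{(j+k)!}\,\bar\partial^{\,j}\partial^k(z\bar z-1)^{j+k},\qquad j,k\ge0.$$
Set $Z_{jk}=0$ if an index is negative. The following facts are classical.

- The $Z_{jk}$ form an $L^2(D)$-orthogonal basis of the polynomials, with $\deg Z_{jk}=j+k$ and $|Z_{jk}|\le1$ on $D$.
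- $\overline{Z_{jk}}=Z_{kj}$ and $Z_{j0}=z^j$. On $\partial D$, $Z_{jk}=z^j\bar z^k$.
- A product of two Zernike polynomials is a linear combination of Zernike polynomials with nonnegative coefficients [Ko]. Evaluating at $z=1$ shows that the coefficients sum to one.

We also have
$$\bar\partial(Z_{j,k+1}-Z_{j-1,k})=(j+k+1)Z_{jk}.\tag{7}$$
This is clear for $j=0$. For $j\ge1$, put $n=j+k$ and $\sigma=z\bar z-1$, and apply $\bar\partial^{\,j}\partial^k/(n+1)!$ to
$$\partial\bar\partial\sigma^{n+1}=(n+1)^2\sigma^n+n(n+1)\sigma^{n-1}.$$

For $f=\sum f_{jk}Z_{jk}$ and $1\le s\le2$, define
$$|f|_s=\sum e^{s(j+k)}|f_{jk}|,\qquad \|f\|_s=\sum(1+j+k)e^{s(j+k)}|f_{jk}|.$$
Both norms are submultiplicative and invariant under conjugation. Iterating (7) gives
$$\bar\partial Z_{jk}=\sum_{l\ge0}(j+k-2l)Z_{j-l,\,k-1-l}.$$
Since $\sum_{l\ge0}e^{-s(1+2l)}<1$, we get $|\bar\partial Z_{jk}|_s\le(j+k)e^{s(j+k)}$, and likewise for $\partial$. This proves the first inequality in (6); the second is elementary.

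The same estimate gives, for $s>1$,
$$\sup_D|\partial^a\bar\partial^{\,c}f|\le(a+c)!\,(s-1)^{-a-c}|f|_s.$$
So functions of finite norm extend analytically to a fixed neighbourhood of $D$.

For $m=1,3$, define real-linear operators
$$S_mf=\sum_{j,k}f_{jk}\frac{Z_{j,k+1}-Z_{j-1,k}}{j+k+1}-\sum_k\frac{\overline{f_{0k}}}{k+1}\,z^{k+1+2m}.$$
Then $\bar\partial S_mf=f$ and $\|S_mf\|_s\le C|f|_s$. On $\partial D$ the terms with $j\ge1$ vanish, so there
$$\bar z^mS_mf=\sum_k\frac{f_{0k}\bar z^{k+1+m}-\overline{f_{0k}}\,z^{k+1+m}}{k+1}\in i\mathbb R.$$

Given a real function $\Lambda$, set
$$v_5=z-z^9,\qquad v_3=-S_3(\Lambda\,\partial v_5+5v_5\,\partial\Lambda),\qquad v_1=-S_1(\Lambda\,\partial v_3+3v_3\,\partial\Lambda).$$
These functions satisfy (4) and the boundary conditions
$$\operatorname{Re}(\bar z^kv_k)=0\quad\text{on }\partial D,\qquad k=1,3,5.\tag{8}$$

The map $\Lambda\mapsto-2\operatorname{Re}\partial(\Lambda v_1)$ comes from a real trilinear map that is bounded from $\|\cdot\|_s$ to $|\cdot|_s$, uniformly in $s$. Its complexification satisfies the hypotheses of §2.3.

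Hence (5) has a real solution $\Lambda_t$ with $\Lambda_0=1$, analytic in $(t,z)$ for small $t$ and $z$ near $D$. By analytic continuation, (3) holds on a slightly larger disc. The operators $S_m$ and $\partial$ reverse parity under $z\mapsto-z$, so $\Lambda_t$ is even and the $v_k$ are odd.

At $\Lambda=1$ we find
$$v_3=9z^8\bar z-8z^7-\bar z,\qquad v_1=-36z^7\bar z^2+56z^6\bar z-20z^5.$$
Here $v_1$ is the solution of $\bar\partial v_1=-\partial v_3$ that vanishes on $\partial D$. Therefore
$$f:=\partial_t\Lambda|_{t=0}=8\operatorname{Re}(63z^6\bar z^2-84z^5\bar z+25z^4),\tag{9}$$
which is the stated expansion.

For small $t$, the metric is close to the Euclidean one. So $\partial D$ is strictly convex and every geodesic leaves $D$.

### 3.2 The conjugacy of billiard maps

Let $\rho=\rho_t(\varphi)=\Lambda_t(e^{i\varphi})^{1/2}$. A unit covector over $e^{i\varphi}$ has tangential momentum
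$$y=p(\partial_\varphi)=\rho\sin(\theta-\varphi).$$
The phase annulus is $\mathbb A_t=\{(\varphi,y):|y|\le\rho_t(\varphi)\}$. Each interior point $a$ has an inward unit lift $\iota_t^+(a)$ and an outward unit lift $\iota_t^-(a)$. The billiard map $T_t$ sends $a$ to $a'$ if the geodesic starting at $\iota_t^+(a)$ exits at $\iota_t^-(a')$. It is the identity on $\partial\mathbb A_t$.

By (8), $v_k=iz^k\gamma_k$ on $\partial D$ with $\gamma_k$ real. So on the boundary
$$b=\sum_{k=1,3,5}\rho^k\gamma_k\sin k(\theta-\varphi).$$
For odd $k$, $\sin k\psi$ is a polynomial in $\sin\psi$. Thus $b=\beta_t(\varphi,y)$ on both lifts, where $\beta_t$ is analytic and polynomial in $y$. Let $\Psi_t$ be the flow of
$$\dot\varphi=\partial_y\beta,\qquad\dot y=-\partial_\varphi\beta.$$
For small $t$ it is analytic and area-preserving near $\mathbb A_0$.

**Step 1: $\Psi_t(\mathbb A_0)=\mathbb A_t$.** At the tangent directions $\theta=\varphi\pm\pi/2$ we have $\partial_\theta b=0$. Hence at those directions
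$$Xb=\pm\rho^{-1}\frac d{d\varphi}\big[\beta(\varphi,\pm\rho)\big].$$
By (3), $\partial_t\rho=-\rho Xb$, and therefore
$$\partial_t(\pm\rho)+\frac d{d\varphi}\big[\beta(\varphi,\pm\rho)\big]=0.$$
This says exactly that the flow transports the graphs $y=\pm\rho_t$.

**Step 2: a conserved quantity.** Let $A_0(x,p)$ be the oriented Euclidean line through $x$ in the direction $p$. Put $A_t=A_0\circ\Phi_t^{-1}$, with $\Phi_t$ from Lemma 1. For small $t$ this is defined over a neighbourhood of $D$. As a function of $(x,p,t)$, it is constant along both $X_h$ and $\partial_t+X_B$. We claim that
$$A_t\circ\iota_t^\pm\circ\Psi_t=A_0\circ\iota_0^\pm.\tag{10}$$

Consider the form $\omega=p\,dx-B\,dt$ and the hypersurface $N=\{(x,p,t):h_t=1\}$. By Lemma 1, the fields $X_h$ and $\partial_t+X_B$ are tangent to $N$. The second lies in $\ker d\omega$ by Hamilton's equations. For the first,
$$d\omega(X_h,\cdot)=-d_{x,p}h-\{h,B\}\,dt=-dh,$$
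which vanishes on $TN$. So both fields lie in the kernel of $d\omega|_N$.

Let $N'\subset N$ consist of the covectors over $\partial D$ whose direction is not tangent to $\partial D$. Along $N'$ there is a unique function $\mu$ such that $Y=\partial_t+X_B+\mu X_h$ is tangent to $N'$. This field lies in the kernel of $d\omega|_{N'}$.

In the coordinates $(\varphi,y,t)$ on either half of $N'$, we have $\omega|_{N'}=y\,d\varphi-\beta\,dt$. The kernel of its differential is spanned by $\partial_t+X_\beta$. Hence $Y=\partial_t+X_\beta$. Since $A$ is constant along $Y$, we obtain (10) in the interior of $\mathbb A_0$, and on the boundary by continuity.

**Step 3: conclusion.** Let $a$ be an interior point and $T_t(a)=a'$. Then $A_t(\iota_t^+a)=A_t(\iota_t^-a')$, because $A_t$ is constant along geodesics. By (10), the covectors $\iota_0^+\Psi_t^{-1}a$ and $\iota_0^-\Psi_t^{-1}a'$ define the same oriented Euclidean line. So $T_0\Psi_t^{-1}a=\Psi_t^{-1}a'$. This proves part 1.

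### 3.3 The caustics

Let $J_0=(x_1p_2-x_2p_1)/|p|$ and $J_t=J_0\circ\Phi_t^{-1}$. This angular function is a function of $A_t$, so it is constant along geodesics. By (10),
$$J_t\circ\iota_t^\pm=y\circ\Psi_t^{-1}.$$
Thus $J_t$ is preserved by reflections at the boundary. By Step 1, its maximum on each boundary fibre is $1$.

The Hamiltonian $B$ is even under the symplectic involution $(x,p)\mapsto(-x,-p)$. It is odd under the antisymplectic involution $(x,p)\mapsto(x,-p)$. So $\Phi_t$ commutes with both. Like $J_0$, the function $J_t$ is therefore even under the first and odd under the second. In particular it vanishes over $x=0$.

Consequently $J_t=r\,j_t(r,\varphi,\theta)$, where $j_t$ is analytic in all variables, including at $r=0$, and $j_0=\sin(\theta-\varphi)$.

For small $t$, the function $j_t(r,\varphi,\cdot)$ has a unique maximum. It is nondegenerate and is attained at an analytic angle $\theta_t(r,\varphi)$. Put
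$$R_t=\max_\theta J_t=r\,m_t(r,\varphi).$$
Here $m_t$ is analytic, $m_0=1$, and $R_t=1$ on $\partial D$. Also $\partial_rR_t>0$ for small $t$. So the curves $C_a=\{R_t=a\}$, $0<a\le1$, foliate $D\setminus\{0\}$.

Apply the implicit function theorem to $\varrho\,m_t(a\varrho,\varphi)=1$. It gives $C_a=\{r=a\varrho_t(a,\varphi)\}$, where $\varrho_t\to1$ in $C^2$ as $t\to0$, uniformly in $a\in[0,1]$. For small $t$ the Euclidean curvature of $C_a$ is then at least $1/(2a)$. Since $d\log\Lambda_t=O(t)$, every $C_a$ is strictly convex for $g_t$.

At $\theta=\theta_t$ we have $\partial_\theta J_t=0$. There the equation $XJ_t=0$ says that $dR_t$ vanishes in the direction $\theta_t$. So the two directions tangent to $C_a$ are $\theta_t$ and $\theta_t+\pi$, and $J_t=\pm a$ on them.

Conversely, take a geodesic chord with $|J_t|=a\in(0,1)$. It avoids the origin, and $R_t$ attains its minimum on the chord at an interior point. At that point the chord is tangent to some $C_{a'}$, so $a'=|J_t|=a$.

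Thus a chord is tangent to $C_a$ if and only if $|J_t|=a$. Reflection preserves this condition, which proves part 2.

### 3.4 The metrics are nowhere Liouville

Suppose that $g_t$, with $t\ne0$, is Liouville on a small open disc. There it has a quadratic integral that is not a multiple of the energy. Write this integral as
$$h^2\big(a+\operatorname{Re}(\Lambda qe^{-2i\theta})\big)$$
with $a$ real. By (1), $q$ is holomorphic and
$$2a_{\bar z}+\Lambda q'+2\Lambda_zq=0.$$
In particular $q\not\equiv0$, since otherwise $a$ would be constant. Since $a_{z\bar z}$ is real,
$$\operatorname{Im}q''+tW=0,\qquad W=\operatorname{Im}\Big(3\frac{\Lambda_z}{t\Lambda}\,q'+2\frac{\Lambda_{zz}}{t\Lambda}\,q\Big).\tag{11}$$
As $t\to0$, the two fractions converge in $C^\infty(D)$ to $f_z$ and $f_{zz}$, with $f$ as in (9).

Equation (11) gives
$$\partial\bar\partial W=0,\qquad q^{(k+2)}=-2it\,\partial^kW\quad(k\ge1).$$
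The expression $\partial^kW$ involves derivatives of $q$ of order at most $k+1$. Put $\nu=|q|+|q'|+|q''|$. By induction we obtain the pointwise bounds
$$|\operatorname{Im}q''|\le C|t|\nu,\qquad |q^{(k)}|\le C_k|t|\nu\quad(k\ge3).$$
The constants do not depend on the small disc.

Now suppose this happens along a sequence $0\ne t_j\to0$, with solutions $q_j$. Choose points $z_j$ with $q_j(z_j)\ne0$, and scale $q_j$ by a positive constant so that $\nu(z_j)=1$. Pass to a subsequence along which $z_j\to z_\infty$ and the 2-jets of $q_j$ at $z_j$ converge.

By the bounds above, all derivatives of $q_j$ at $z_j$ converge to the derivatives at $z_\infty$ of a nonzero polynomial
$$q=c_0+c_1z+c_2z^2,\qquad c_2\in\mathbb R.$$
Pass to the limit in every derivative of $\partial\bar\partial W=0$ at $z_j$. It follows that the polynomial $\partial\bar\partial\operatorname{Im}(3f_zq'+2f_{zz}q)$ vanishes to infinite order at $z_\infty$, hence identically.

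By (9), $f_{z\bar z}$ is a nonzero real multiple of
$$\kappa=9z^5\bar z+9z\bar z^5-5z^4-5\bar z^4.$$
So $2q\kappa_{zz}+5q'\kappa_z+3q''\kappa$ is real-valued. Its last term is real, so the following polynomial is real-valued too:
$$2q\kappa_{zz}+5q'\kappa_z=\sum_{l=0}^2c_l\big[(360+225l)z^{l+3}\bar z-(120+100l)z^{l+2}\big]+45q'\bar z^5.$$
The monomials $\bar z^2,\bar z^3,\bar z^4$ do not occur in it. Hence the coefficients of $z^2,z^3,z^4$ must vanish. This gives $c_0=c_1=c_2=0$, a contradiction. Theorem A is proved. ∎

## 4. Proof of Theorem B

Now $g_*$ is the round metric, and angular functions are functions on its unit circle bundle $SO(3)$.

### 4.1 Norms

Let $\pi_\ell$ be the irreducible unitary representation of dimension $2\ell+1$. For $f(R)=\sum_\ell\operatorname{tr}(f_\ell\,\pi_\ell(R))$, put
$$|f|_s=\sum e^{s\ell}\|f_\ell\|_{\rm tr},\qquad\|f\|_s=\sum(1+\ell)e^{s\ell}\|f_\ell\|_{\rm tr},$$
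where $\|\cdot\|_{\rm tr}$ is the trace norm.

These norms are submultiplicative. Indeed, $\pi_\ell\otimes\pi_m$ is a direct sum of representations $\pi_j$ with $j\le\ell+m$, and passing to diagonal blocks does not increase the trace norm. The norms are also invariant under conjugation.

A left-invariant vector field multiplies $f_\ell$ by a matrix of norm $O(\ell)$, which gives (6). The operators $\Pi_0,\Pi_\pm$ multiply $f_\ell$ by orthogonal projections, so they are contractions.

Analyticity on a compact Lie group is equivalent to exponential decay of the Fourier coefficients. Thus functions of finite norm with $s>0$ are analytic. Conversely, functions that are holomorphic and uniformly bounded on a fixed complex neighbourhood of $SO(3)$ are uniformly bounded in $\|\cdot\|_s$ for some $s>0$.

### 4.2 The evolution

Let $L=(p\times x)/|p|$. It takes values in the unit sphere $\mathbb S\subset\mathbb R^3$, whose coordinates we call $w_1,w_2,w_3$. Put $\xi=w_1+iw_2$. The angular first integrals of the round metric are the functions $\phi(L)$. The commutation relations of angular momentum give
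$$\{h_0\,\kappa(L),\phi(L)\}=[\kappa,\phi](L),\qquad[\kappa,\phi]:=w\cdot(\nabla\kappa\times\nabla\phi).\tag{12}$$

Fix an odd, complex-valued, real-analytic function $K$ on $\mathbb S$, extended to $\mathbb R^3\setminus0$ with homogeneity zero. We seek a metric $e^{2u}g_*$ and an $\mathbb R^3$-valued angular function $G$, odd in $p$, such that
$$\begin{gathered}
b=\Pi_+K(G)+\Pi_-\bar K(G),\\
\partial_tu=-\Pi_0Xb,\qquad\partial_tG=-\{hb,G\},\qquad u_0=0,\quad G_0=L.
\end{gathered}\tag{13}$$

**Lemma 3.** System (13) has a real-analytic solution for small $t$. This solution satisfies $XG=0$ and (3).

*Proof.* By Cauchy's estimates and §4.1, $\|(\partial^\alpha K)(L)/\alpha!\|_s\le C^{1+|\alpha|}$ for small $s$. So the Taylor series of $K(G)$ and $\bar K(G)$ define bounded holomorphic maps on a ball $\|G-L\|_s<R$, with $R$ independent of $s$.

The right sides of (13) are built by products and $\Pi_0$ from $e^{-u}$, $b$, $G$ and their first derivatives. By (6) they are bounded in $|\cdot|_s$. They preserve reality, and by (2) they preserve the oddness of $G$. So §2.3 gives a solution.

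Put $E=XG$ and $\varepsilon=(1-\Pi_0)Xb$. The functions $b$ and $K(G)$ have only odd modes, and their positive modes agree. So $Xb$ and $X(K(G))=dK(G)E$ have the same positive modes. Hence
$$\varepsilon=2\operatorname{Re}\Pi_+\big(dK(G)E\big).$$
The operator $\mathcal D=\partial_t+\{hb,\cdot\}$ is a derivation of the Poisson bracket. By (13), $\mathcal DG=0$ and $\mathcal Dh=-h\varepsilon$. Since $E=\{h,G\}$, we get
$$\partial_tE=-\{hb,E\}-\{h\varepsilon,G\}.$$
This equation is real-linear and homogeneous in $E$, and $E=0$ at $t=0$. So all Taylor coefficients of $E$ in $t$ vanish. Thus $E=0$ and $\varepsilon=0$, which gives (3). ∎

By Lemma 1, the geodesic flow of $g_t=e^{2u_t}g_*$ is conjugate to the round one, so $g_t$ is Zoll. Moreover $G_t\circ\Phi_t=L$. Hence $G_t$ is a submersion onto $\mathbb S$, and (12) holds with $(h_t,G_t)$ in place of $(h_0,L)$.

The key property of (13) is that
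$$c:=K(G)-b=\Pi_-\big((K-\bar K)(G)\big)\quad\text{has only negative modes.}\tag{14}$$

### 4.3 Which polynomial integrals survive

Let $\mathcal P_d$ be the space of restrictions to $\mathbb S$ of complex polynomials of degree at most $d$.

**Lemma 4.** Let $\phi_t$ be an analytic family of functions on $\mathbb S$ with $\partial_t\phi_t=[K,\phi_t]$ and $\phi_0\in\mathcal P_d$. Then $\phi_t(G_t)$ has no modes above $d$.

*Proof.* By (12) and (13), the function $A=\phi_t(G_t)$ satisfies $\partial_tA=\{hc,A\}$. At $t=0$ it has no modes above $d$, since $L$ has modes $\pm1$. By (2), (14) and induction, the same holds for every Taylor coefficient of $A$ in $t$. ∎

**Lemma 5.** If $\chi$ is a smooth complex function on $\mathbb S$ and $\chi(L)$ has no modes above $d$, then $\chi\in\mathcal P_d$.

*Proof.* The condition defines a closed, rotation-invariant, complex subspace of $L^2(\mathbb S)$. Such a subspace is a sum of full spaces of spherical harmonics. The harmonic $\xi^\ell$ does not belong to it when $\ell>d$, because mode $\ell$ of $\xi(L)^\ell$ is $(\Pi_+\xi(L))^\ell\not\equiv0$. ∎

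**Lemma 6.** Suppose $d(g_{t_j})\le d$ for a sequence $0\ne t_j\to0$. Then there is a nonconstant real $\phi\in\mathcal P_d$ with $[\operatorname{Im}K,\phi]\in\mathcal P_d$.

*Proof.* Real angular functions with modes in $[-d,d]$ are the sections of a finite-rank bundle over $S^2$. On them, the geodesic vector field $X_t$ of $g_t$ acts as a first-order differential operator. Its symbol is multiplication by a nonzero linear form in $(\cos\theta,\sin\theta)$, which is injective. So the elliptic estimate
$$\|R\|_{H^{m+1}}\le C_m\|X_0R\|_{H^m}$$
holds for $R$ orthogonal to $\ker X_0$. By Lemma 5, this kernel consists of the functions $\phi(L)$ with $\phi\in\mathcal P_d$ real.

Choose nonzero sections $A_j$ of mean zero with $X_{t_j}A_j=0$. Write $A_j=\phi_j(L)+R_j$ with $R_j\perp\ker X_0$. Then $X_0R_j=-(X_{t_j}-X_0)A_j$. For each $m$ and all large $j$, the estimate gives
$$\|R_j\|_{H^m}\le C_m'|t_j|\,\|\phi_j\|_{L^2}.$$
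We may therefore normalize $\|\phi_j\|_{L^2}=1$. Along a subsequence, $\phi_j\to\phi$ and $R_j/t_j\to R$ in $C^\infty$. The limit $\phi$ is real and nonconstant, and
$$X_0R+\dot X\phi(L)=0,\qquad \dot X:=\partial_tX_t|_{t=0}.$$

Differentiating $X_t\phi(G_t)=0$ at $t=0$ gives $\dot X\phi(L)=X_0\{h_0b_0,\phi(L)\}$. Hence
$$R+\{h_0b_0,\phi(L)\}=\psi(L)$$
for some real function $\psi$. By (12),
$$(\psi-[K,\phi])(L)=R-\{h_0c_0,\phi(L)\}.$$
By (2) and (14), the right side has no modes above $d$. Lemma 5 gives $\psi-[K,\phi]\in\mathcal P_d$. Now take imaginary parts. ∎

We need one algebraic fact. Let $\phi$ be a nonzero polynomial function on $\mathbb S$. Its *degree* is the least $e$ with $\phi\in\mathcal P_e$. In its homogeneous part of degree $e$, substitute
$$\xi=a_1^2,\qquad\bar\xi=-a_2^2,\qquad w_3=a_1a_2.$$
This parametrizes the complex cone $w\cdot w=0$. So the result is a well-defined nonzero binary form $\sigma(\phi)$ of degree $2e$, and $\sigma$ is multiplicative.

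Under this substitution, the bracket of homogeneous polynomials becomes $i/2$ times the Jacobian. It suffices to check this on
$$[\xi,w_3]=i\xi,\qquad[\bar\xi,w_3]=-i\bar\xi,\qquad[\xi,\bar\xi]=-2iw_3.\tag{15}$$

**Lemma 7.** Let $F$ have degree $n$, and suppose $\sigma(F)$ has a simple linear factor. If $\phi$ has degree $e$ with $1\le e<n$, then $[F,\phi]$ is nonzero and has degree $n+e-1\ge n$.

*Proof.* Otherwise the Jacobian of $\sigma(F)$ and $\sigma(\phi)$ vanishes. By Euler's identity, $\sigma(F)^e/\sigma(\phi)^n$ is then constant. Comparing multiplicities of the simple factor gives $n\mid e$, which is impossible. ∎

### 4.4 The examples

**Odd $n\ge3$.** Take $K=\xi^n/(in)$. By (15),
$$[K,\xi]=0,\qquad[K,w_3]=\xi^n,\qquad[K,\bar\xi]=-2w_3\xi^{n-1}.$$
So each of the three families
$$\xi,\qquad w_3+t\xi^n,\qquad\bar\xi-2tw_3\xi^{n-1}-t^2\xi^{2n-1}$$
satisfies the hypothesis of Lemma 4 with $d=1$. Put $\Xi=G_1+iG_2$, where $G_1,G_2,G_3$ are the components of $G$. Applying the lemma to the three families in turn, we find:

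- $\Xi$ has no modes above $1$;
- $G_3$ has no modes above $n$;
- $\bar\Xi$ has no modes above $2n-1$.

The functions $G_3$ and $G_1=(\Xi+\bar\Xi)/2$ are real and odd in $p$. Hence $h^nG_3$ and $h^{2n-1}G_1$ are homogeneous polynomials in $p$. They are first integrals by Lemma 3. Together with $h^2$ they are functionally independent, since $G$ is a submersion onto $\mathbb S$.

The form $\sigma(\operatorname{Im}K)$ is a nonzero multiple of $a_1^{2n}-a_2^{2n}$, which has simple factors. By Lemma 7, no nonconstant $\phi\in\mathcal P_{n-1}$ has $[\operatorname{Im}K,\phi]\in\mathcal P_{n-1}$. Lemma 6 now gives $d(g_t)=n$ for all small $t\ne0$.

**Even $n\ge4$.** Put
$$P=w_3\sqrt{2+\operatorname{Re}\xi^{n-2}},\qquad F=P^2,\qquad K=iP.$$
Then $P$ is odd and analytic on $\mathbb S$, and $F$ is a real even polynomial of degree $n$ with $[K,F]=0$. By Lemma 4, $h^nF(G)$ is a polynomial integral of degree $n$. It is not a function of the energy.

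The form
$$\sigma(F)=\tfrac12a_1^2a_2^2\,(a_1^{2n-4}+a_2^{2n-4})$$
has a simple linear factor. Suppose that $\phi\in\mathcal P_{n-1}$ is nonconstant and $Q=[P,\phi]$ is a polynomial. Then $[F,\phi]=2PQ$, which is nonzero by Lemma 7. Squaring and applying $\sigma$ gives
$$\sigma([F,\phi])^2=4\,\sigma(F)\,\sigma(Q)^2.$$
The simple factor has even multiplicity on the left and odd multiplicity on the right, a contradiction. Lemma 6 again gives $d(g_t)=n$ for all small $t\ne0$. Theorem B is proved. ∎

## 5. Proof of Theorem C

By uniformization we may assume $g=\Lambda_0g_*$, with $g_*$ round and $\Lambda_0$ analytic. We use the norms of §4.1.

The operators $\eta_\pm$ are the ladder operators of $\mathfrak{so}(3)$. Let $k\ge1$. In the $\ell$-th block, $\eta_-$ sends mode $-k$ to mode $-k-1$ with a factor of modulus
$$\tfrac12\sqrt{(\ell-k)(\ell+k+1)}.$$
So its kernel $\mathcal H_k$ on mode $-k$ has complex dimension $2k+1$. It also has a right inverse $S_k$, defined on all of mode $-k-1$, with $\|S_kf\|_s\le C|f|_s$.

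Fix an odd $m$ and data $c_k\in\mathcal H_k$ for $k=1,3,\dots,m$. These data form a real vector space of dimension $(m+1)(m+2)$. Solve (4) by
$$v_m=c_m,\qquad v_{k-2}=c_{k-2}-S_{k-2}(\Lambda\eta_+v_k+kv_k\eta_+\Lambda).$$
The right side of (5) is then a real polynomial map of $\Lambda$, bounded on balls from $\|\cdot\|_s$ to $|\cdot|_s$. By §2.3 and Lemmas 1 and 2, we obtain an analytic family $g_t$ with conjugate geodesic flows.

The initial velocity $\dot g_0$ depends real-linearly on the data. It vanishes exactly when $h_0^mb_0$ is a polynomial integral of $g$, and $b_0$ determines the data. On a connected surface, the homogeneous polynomial integrals of degree $m$ form a space of dimension at most $(m+1)(m+2)/2$; see [KM]. So the velocities $\dot g_0$ form a space of dimension at least $(m+1)(m+2)/2$.

For $m\ge3$ this exceeds $6$, the dimension of the space of conformal vector fields. Choose the data so that $\dot g_0\ne\mathcal L_Yg$ for every conformal vector field $Y$.

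Suppose that $g_{t_j}=\gamma_j^*g$ for diffeomorphisms $\gamma_j$ and a sequence $0\ne t_j\to0$. The maps $\gamma_j$ are conformal, with conformal factors uniformly bounded above and below. So a subsequence converges in the conformal group to an isometry of $g$.

After composing with isometries of $g$, we may write $\gamma_j=\exp Y_j$. Here $Y_j\to0$ lies in a fixed complement to the Killing fields inside the conformal vector fields. Then
$$t_j\dot g_0+O(t_j^2)=\mathcal L_{Y_j}g+O(|Y_j|^2).$$
The map $Y\mapsto\mathcal L_Yg$ is injective on that complement, so $Y_j=O(t_j)$. A limit point $Y$ of $Y_j/t_j$ satisfies $\dot g_0=\mathcal L_Yg$, a contradiction. ∎
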